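\documentclass{amsart}
\usepackage{enumerate}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[total={6.5in,8.75in}, top=1.2in, left=0.9in, includefoot]{geometry}
\usepackage{parskip}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\F}{\mathbb F_2}
\newcommand{\A}{\mathcal A}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\St}{\mathrm{St}}

\begin{document}

\title{A proof of the Curtis conjecture on spherical classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
Cocycles on the orbit complexes of the Barratt-Eccles operad define mod $2$ characters of the stable homotopy groups of spheres. The Curtis conjecture asserts that the only non-zero characters obtained in this way, in positive degrees, are the Hopf and Kervaire invariants. We prove this conjecture. It follows that the mod $2$ Hurewicz homomorphism of $Q_0S^0$ is non-zero in exactly nine positive degrees. The proof turns a spherical class into an extension of an ideal of the Dickson algebra, and rules this extension out by repeatedly halving its degrees.
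\end{abstract}

\section{Introduction}

Let $Q_0S^0$ be the base point component of $\Omega^\infty \Sigma^\infty S^0$. Its homotopy groups are the stable stems, and its mod $2$ homology is completely known. The two are compared by the \textbf{Hurewicz homomorphism}
\begin{equation*}
h : \pi_n^s = \pi_n(Q_0S^0) \to H_n(Q_0S^0; \F),
\end{equation*}
whose values are called \textbf{spherical classes}. For $n > 0$, two kinds of elements are known to have a non-zero image:
\begin{enumerate}[1.]
\item the elements of Hopf invariant one,
\item the elements of Kervaire invariant one.
\end{enumerate}
The \textbf{Curtis conjecture} says that there are no others.

We come to this question from the cochain level. The Barratt-Eccles operad $\mathcal E$ acts on the cochains of a space \cite{BF04}, and the cup-$i$ products come from cycles in its orbit complex $\mathcal E(2)_{\Sigma_2}$. In \cite{MM20}, Medina-Mardones uses a chain homotopy from $\mathcal E(2)$ to $\mathcal E(4)$ to write the Cartan formula as an explicit coboundary. That construction serves a program in which characters of bordism groups are described by cochain formulae \cite{BM16,KT17}. For framed bordism the operad is itself the model, since $\mathcal E(l)_{\Sigma_l}$ computes the homology of $B\Sigma_l$, which approaches that of $Q_0S^0$ as $l$ grows. Every cocycle on it therefore defines a character
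\begin{equation*}
\pi_n^s \to \F.
\end{equation*}
The Hopf invariant comes from arity $2$ and the Kervaire invariant from arity $4$. The conjecture predicts that the higher arities add nothing.

Curtis announced the statement as a theorem in \cite{Cur75}. Wellington found a gap in the argument \cite{Wel82}, and as far as we know the problem has been open since. Much of the later work goes through the \textbf{Dickson algebras}, which are dual to the homogeneous parts of the Dyer-Lashof algebra \cite{Mad75}. Lannes and Zarati \cite{LZ87} constructed an algebraic approximation to $h$ with values in their duals, and Kuhn \cite{Kuh18} proved a general form of the compatibility of $h$ with the Adams filtration. Hung conjectured that this approximation vanishes in positive stems above filtration $2$ \cite{Hun97}. See \cite{HP95,HN01} for results in that direction. Such vanishing does not by itself control $h$, because the filtration may jump. Zare \cite{Zar17} proved the analogue of the conjecture for some finite loop spaces of spheres.

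In this paper we prove the conjecture in all degrees (Theorem \ref{theorem: main}). Together with the solutions of the Hopf and Kervaire invariant problems, this shows that for $n>0$
\begin{equation*}
h(\pi_n^s) \cong
\begin{cases}
\F & n = 1, 2, 3, 6, 7, 14, 30, 62, 126, \\
0 & \text{otherwise.}
\end{cases}
\end{equation*}

The argument has two parts. A non-zero spherical class first appears in some arity $2^{r+1}$. We show that it then determines a stable map from $S^n$ to $B\Sigma_{2^r}$ which is detected by a Steenrod square in its cone. Detecting Hurewicz images in this way is a classical idea, used for this problem by Eccles \cite{Ecc81} and Zare \cite{Zar17}. The cohomology of the cone contains an extension of an ideal of the Dickson algebra.

The second part shows that for $r > 1$ no such extension exists. We use Kameko's halving map \cite{Kam90}, whose counterpart for the Dickson algebra was introduced by Hung \cite{Hun97}. The new point is that the \emph{extension} can be halved as well. After finitely many halvings a short computation with $Sq^2$ gives a contradiction.

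We do not treat odd primes, and we do not prove the algebraic conjecture of \cite{Hun97}.

\section{Conventions and preliminaries}

Homology and cohomology have coefficients in $\F$ unless others are shown.

\subsection{Modules over the Steenrod algebra} \label{subsection: modules}

Modules over the Steenrod algebra $\A$ are graded cohomologically, and $M[m]$ denotes $M$ with its degrees raised by $m$. We write $Sq = \sum_a Sq^a$, so that the Cartan formula reads $Sq(xy) = Sq(x)Sq(y)$.

A functional $\xi : M^d \to \F$ is \textbf{annihilated} if it vanishes on $Sq^a M^{d-a}$ for all $a > 0$. An \textbf{extension of $M$ in degree $e$} is an exact sequence of $\A$-modules
\begin{equation*}
0 \to \F\{\theta\} \to \widetilde M \to M \to 0 \qquad |\theta| = e.
\end{equation*}
We identify $\widetilde M$ with $M$ in all degrees other than $e$.

The \textbf{Milnor primitives} $q_0 = Sq^1$, $q_1 = Sq^1Sq^2 + Sq^2Sq^1, \dots$ have odd degrees $2^{i+1}-1$. They commute and square to zero. On the cohomology of a space they act as derivations, with $q_i v = v^{2^{i+1}}$ when $|v| = 1$. The left and right ideals they generate coincide, and the quotient of $\A$ by this ideal is a copy of $\A$ with doubled degrees, via $Sq^{2a} \mapsto Sq^a$ and $Sq^{2a+1} \mapsto 0$ \cite{Mil58}. Hence
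\begin{equation*}
EM = \sum_{i \geq 0} q_i M
\end{equation*}
is a submodule of $M$, and we can define an $\A$-module $M^\flat$ by
\begin{equation*}
(M^\flat)^k = (M/EM)^{2k+1} \qquad Sq^a [x] = [Sq^{2a} x].
\end{equation*}

\subsection{The Dickson algebra}

Let $V_r = (\mathbb Z/2)^r$ with $r \geq 1$, so that $H^*(BV_r) = \F[v_1, \dots, v_r]$. The ring of $GL(V_r)$-invariants is the \textbf{Dickson algebra} $D_r = \F[c_0, \dots, c_{r-1}]$, where
\begin{equation} \label{equation: dickson}
\prod_{v \in H^1(BV_r)} (X + v) = \sum_{j=0}^r c_j X^{2^j} \qquad c_r = 1 \qquad |c_j| = 2^r - 2^j.
\end{equation}
(See for example \cite{Wil83}.) The class $c_0$ is the product of the non-zero linear forms, and it equals the determinant of $\big(v_j^{2^i}\big)_{0 \leq i < r,\, 1 \leq j \leq r}$. The Cartan formula gives
\begin{equation} \label{equation: Sq c0}
Sq(c_0) = c_0 (c_0 + c_1 + \cdots + c_r),
\end{equation}
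so each ideal $c_0^k D_r$ is an $\A$-submodule.

We denote the generators of $D_{r+1}$ by $C_0, \dots, C_r$. Restriction to a hyperplane of $V_{r+1}$ sends $C_0$ to $0$ and $C_{j+1}$ to $c_j^2$.

\subsection{Symmetric groups} \label{subsection: symmetric groups}

Call a class in $H^*(B\Sigma_k)$ \textbf{induced} if it is a sum of transfers from subgroups $\Sigma_i \times \Sigma_{k-i}$ with $0 < i < k$. If $k$ is not a power of $2$, one of these subgroups has odd index, and every class is induced. If $k = 2^r$, we embed $V_r$ in $\Sigma_k$ by translations. The restriction
\begin{equation*}
H^*(B\Sigma_{2^r}) \to H^*(BV_r) \qquad y \mapsto \bar y
\end{equation*}
has image $D_r$, and its kernel consists of the induced classes \cite{Mad75,Mui75,GSS12}. The Stiefel-Whitney class $w_{2^r - 2^j}$ of the permutation representation restricts to $c_j$.

The class $w = w_{2^r-1}$ is the Euler class of the reduced permutation representation. It vanishes on each $\Sigma_i \times \Sigma_{k-i}$, so it annihilates the induced classes. Restriction therefore gives isomorphisms of $\A$-modules
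\begin{equation} \label{equation: euler ideal}
w^j H^*(B\Sigma_{2^r}) \cong c_0^j D_r \qquad j \geq 1.
\end{equation}

For a class $y \in H^p(Z)$, we write $P(y) \in H^{2p}\big((Z \times Z)_{h\Sigma_2}\big)$ for its \textbf{external square}, and $t$ for the degree $1$ class coming from $B\Sigma_2$. The operation $P$ is multiplicative, and $P(y)$ restricts on the diagonal $B\Sigma_2 \times Z$ to $\sum_j t^{p-j} Sq^j y$.

\subsection{The Barratt-Eccles model} \label{subsection: model}

Let $Z$ be a pointed space and $QZ = \Omega^\infty\Sigma^\infty Z$. The action of the Barratt-Eccles operad provides maps $(Z^N)_{h\Sigma_N} \to QZ$. We use three standard facts.

\begin{enumerate}[1.]
\item Given an $N$-sheeted covering $Y \to X$ and a map $Y \to Z$, the composition $X \to (Z^N)_{h\Sigma_N} \to QZ$ is adjoint to the stable transfer of the covering followed by $Y \to Z$ \cite{KP72}.

\item If $Z$ is connected, $QZ$ splits stably as the wedge of the spaces $(Z^{\wedge k})_{h\Sigma_k}$ for $k \geq 1$, formed with pointed orbits. The projection to the second summand is the \textbf{James-Hopf map}. It is trivial on $Z$. On $(Z^N)_{h\Sigma_N}$ it is the transfer for the covering by two-element subsets of $\{1, \dots, N\}$, followed by the map that retains the two corresponding coordinates \cite{BE74,CMT78}.

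\item The map $B\Sigma_l \to QS^0$ defined by the standard $l$-sheeted covering extends to the plus construction $B\Sigma_l^+$. For $l$ large relative to $n$, it identifies $\pi_n$ and $H_n$ of $B\Sigma_l^+$ with those of a component of $QS^0$ \cite{BP72}.
\end{enumerate}

\section{Extensions of Dickson ideals}

In this section we fix $r \geq 1$ and write $D = D_r$.

\subsection{The Milnor primitives and the Kameko map}

Consider the monomials $c^\alpha = c_0^{\alpha_0} \cdots c_{r-1}^{\alpha_{r-1}}$ of $D[c_0^{-1}]$, to which the derivations $q_i$ extend. We call $\alpha_0$ the \textbf{height} of $c^\alpha$ and put $|\alpha| = \sum_j \alpha_j$.

\begin{lemma} \label{lemma: primitives}
We have
\begin{equation*}
q_{j-1}\, c^\alpha = \alpha_j\, c_0 c_j^{-1} c^\alpha \quad (1 \leq j \leq r-1) \qquad \text{and} \qquad q_{r-1}\, c^\alpha = |\alpha|\, c_0 c^\alpha.
\end{equation*}
\end{lemma}

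\begin{proof}
Every linear form $v$ is a root of (\ref{equation: dickson}). Applying $q_{k-1}$ to this equation gives
\begin{equation*}
\sum_{j<r} q_{k-1}(c_j)\, v^{2^j} = c_0\, v^{2^k}.
\end{equation*}
For $k = r$ the right-hand side equals $c_0 \sum_{j<r} c_j v^{2^j}$. A polynomial of degree less than $2^r$ with $2^r$ roots is zero, so we may compare coefficients. We find that $q_{k-1} c_j = \delta_{jk}\, c_0$ for $1 \leq k < r$, and that $q_{r-1} c_j = c_0 c_j$. The Leibniz rule finishes the proof.
\end{proof}

\begin{definition}
A monomial $c^\alpha$ is \textbf{special} if the $r$ integers $\alpha_1, \dots, \alpha_{r-1}, |\alpha|$ are all odd. The height of a special monomial is congruent to $r$ modulo $2$.
\end{definition}

\begin{lemma} \label{lemma: free}
Let $k \geq 1$.
\begin{enumerate}[(a)]
\item A non-special monomial of height $k$ equals $q_i\, c^\beta$ for some $i < r$ and some $c^\beta$ of height $k-1$.
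\item If $x_0, \dots, x_{r-1} \in c_0^k D$ satisfy $\sum_i q_i x_i = 0$, there are $x_{ij} = x_{ji} \in c_0^{k-1} D$ with $x_i = \sum_{j<r} q_j x_{ij}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assign to $c^\alpha$ the vector $(\alpha_1, \dots, \alpha_{r-1}, |\alpha|)$ modulo $2$. By Lemma \ref{lemma: primitives}, for $1 \leq j \leq r$ the operation $q_{j-1}$ kills the monomials whose $j$-th entry is $0$. It maps those whose $j$-th entry is $1$ bijectively onto those whose $j$-th entry is $0$, keeping the other entries and raising the height by one. This proves (a).

It also shows that $D[c_0^{-1}]$ is free on the special monomials over the exterior algebra on $q_0, \dots, q_{r-1}$. In this algebra the relations among the generators are generated by $q_iq_i = 0$ and $q_iq_j + q_jq_i = 0$. Since each $q_i$ is homogeneous for the height, (b) follows.
\end{proof}

\begin{definition}
The \textbf{Kameko map} is the linear endomorphism $\psi$ of $\F[v_1, \dots, v_r]$ given on monomials by
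\begin{equation*}
\psi\big(v_1^{2a_1+1} \cdots v_r^{2a_r+1}\big) = v_1^{a_1} \cdots v_r^{a_r}
\end{equation*}
and by $0$ if some exponent is even.
\end{definition}

\begin{lemma} \label{lemma: kameko}
The Kameko map satisfies
\begin{equation*}
\psi(F^2 G) = F \psi(G) \qquad \psi\, Sq^{2a} = Sq^a\, \psi \qquad \psi\, q_i = 0.
\end{equation*}
It vanishes on the non-special monomials of $D$, and on the special ones
\begin{equation} \label{equation: kameko}
\psi(c^\alpha) = c_0^{(\alpha_0 + r - 2)/2} \prod_{j=1}^{r-1} c_j^{(\alpha_j - 1)/2}.
\end{equation}
\end{lemma}

\begin{proof}
The first identity is clear. The second follows from the Cartan formula, using that $Sq(v^{2b})$ involves only even powers of $v$ and that $\binom{2b+1}{2a} \equiv \binom{b}{a}$. For the third, write $q_i = \sum_j v_j^{2^{i+1}} \partial_j$ with $\partial_j = \partial/\partial v_j$, and note that $\partial_j G$ involves only even powers of $v_j$.

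The $\partial_j$ square to zero and commute with each other and with multiplication by squares. Hence
\begin{equation*}
q_0 \cdots q_{r-1}\, G = \det\big(v_j^{2^{i+1}}\big)\, \partial_1 \cdots \partial_r\, G = c_0^2\, \psi(G)^2.
\end{equation*}
For $G = c^\alpha$, Lemma \ref{lemma: primitives} shows that the left-hand side is $c_0^r c^\alpha / (c_1 \cdots c_{r-1})$ if $c^\alpha$ is special, and $0$ if it is not.
\end{proof}

The map $\psi$ sends distinct special monomials to distinct monomials. Combining this with Lemma \ref{lemma: free}(a), we obtain
\begin{equation} \label{equation: kernel}
c_0^k D \cap \ker \psi \ \subseteq\ E\big(c_0^{k-1} D\big) \qquad k \geq 1.
\end{equation}

\subsection{Statement of the vanishing theorem}

For $m \geq 0$ consider the $\A$-modules
\begin{equation*}
L(m) = \big(c_0^m D\big)[m] \qquad N(m) = \big(c_0^{m+1} D\big)[m].
\end{equation*}
The only generator of $D$ of odd degree is $c_0$. So the degree of $c^\alpha$ in $L(m)$ is congruent to $\alpha_0 - m$ modulo $2$. In particular, $L(m)$ and $N(m)$ agree in odd degrees.

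\begin{theorem} \label{theorem: vanishing}
Let $d$ be odd and $(r,m) \neq (1,0)$. Let $\xi$ be an annihilated functional on $L(m)$ in degree $d$. Suppose that $N(m)$ has an extension $\widetilde N$ in degree $2d+1$ such that
\begin{equation} \label{equation: hopf}
Sq^{d+1} y = \xi(y)\, \theta \qquad \text{for all } y \in N(m)^d.
\end{equation}
Then $\xi = 0$.
\end{theorem}

\subsection{Proof of the vanishing theorem}

The proof takes four lemmas. The first halves the functional, the next two halve the extension, and the last starts an induction. We write $d = 2d'+1$.

\begin{lemma} \label{lemma: halving the functional}
Let $\xi$ be a non-zero annihilated functional on $L(m)$ in degree $d$. Then
\begin{equation*}
m' = (m + r - 1)/2
\end{equation*}
is an integer, and $\xi = \xi' \circ \psi$ for a non-zero annihilated functional $\xi'$ on $L(m')$ in degree $d'$.
\end{lemma}

\begin{proof}
The monomials of $L(m)^d$ have height at least $m+1$. By (\ref{equation: kernel}), $\xi$ vanishes on the kernel of $\psi$. So $L(m)^d$ contains a special monomial. Its height is congruent to both $m+1$ and $r$, hence $m'$ is an integer.

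By (\ref{equation: kameko}), $\psi$ now maps $L(m)^{2k+1}$ onto $L(m')^k$ for every $k$. Thus $\xi = \xi' \circ \psi$ for a unique $\xi'$. It is annihilated because $\xi'(Sq^a \psi x) = \xi(Sq^{2a} x) = 0$ for $a > 0$.
\end{proof}

\begin{lemma} \label{lemma: theta survives}
Let $m \equiv r-1$ modulo $2$, and let $\widetilde N$ be an extension of $N(m)$ in an odd degree. Then $\theta \notin E \widetilde N$.
\end{lemma}

\begin{proof}
Suppose that $\theta = \sum_i q_i x_i$. The $x_i$ have even degrees, and in even degrees $\widetilde N = N(m)$.

A monomial of even degree in $N(m)$ has height at least $m+2$ and congruent to $r-1$, so it is not special. By Lemma \ref{lemma: free}(a), each $x_i$ lies in $\sum_{j<r} q_j \widetilde N$. As the Milnor primitives commute, we can rewrite the terms with $i \geq r$ and assume that
\begin{equation*}
\theta = \sum_{i<r} q_i x_i.
\end{equation*}
In $N(m)$ this sum is zero. Lemma \ref{lemma: free}(b) with $k = m+2$ gives homogeneous elements $x_{ij} = x_{ji}$ of $N(m)$ with $x_i = \sum_j q_j x_{ij}$. Lift them symmetrically to $\widetilde N$. The last equation still holds there, since it has even degree. Therefore $\theta = \sum_{i,j} q_i q_j x_{ij} = 0$, a contradiction.
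\end{proof}

\begin{lemma} \label{lemma: halving the extension}
Let $\xi$, $\xi'$ and $m'$ be as in Lemma \ref{lemma: halving the functional}. If $N(m)$ has an extension in degree $2d+1$ satisfying (\ref{equation: hopf}), then $N(m')$ has an extension in degree $2d'+1$ in which
\begin{equation*}
Sq^{d'+1} y' = \xi'(y')\, \theta \qquad \text{for all } y' \in N(m')^{d'}.
\end{equation*}
\end{lemma}

\begin{proof}
By Lemma \ref{lemma: theta survives}, $\widetilde N^\flat$ is an extension of $N(m)^\flat$ in degree $d = 2d'+1$. By Lemma \ref{lemma: kameko}, $\psi$ induces a map of $\A$-modules $N(m)^\flat \to L(m')$.

Let $B \subseteq N(m)^\flat$ be the submodule of classes represented by elements of $c_0^{m+2} D$. By (\ref{equation: kernel}), $\psi$ is injective on $B$. The special monomials of $c_0^{m+2} D$ are those of height at least $m+3$, so (\ref{equation: kameko}) shows that $\psi(B) = N(m')$.

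The preimage of $B$ in $\widetilde N^\flat$ is thus an extension of $N(m')$. If $y \in c_0^{m+2}D$ represents $y'$, then
\begin{equation*}
Sq^{d'+1} y' = [Sq^{d+1} y] = \xi(y)\, \theta = \xi'(y')\, \theta. \qedhere
\end{equation*}
\end{proof}

\begin{lemma} \label{lemma: base}
Let $m \equiv r-1$ modulo $2$ with $(r,m) \neq (1,0)$, and let $d \equiv 1$ modulo $4$. In any extension $\widetilde N$ of $N(m)$ in degree $2d+1$, we have $Sq^{d+1} y \in E\widetilde N$ for all $y \in N(m)^d$.
\end{lemma}

\begin{proof}
Since $d'$ is even, $Sq^{d'+1} = Sq^1 Sq^{d'}$. Doubling this relation and $Sq^1Sq^1 = 0$, we see that on $\widetilde N / E \widetilde N$
\begin{equation*}
Sq^{d+1} = Sq^2 Sq^{d-1} \qquad Sq^2 Sq^2 = 0.
\end{equation*}
The class $Sq^{d-1} y$ has degree less than $|\theta|$. It therefore suffices to show that, in $N(m)$,
\begin{equation} \label{equation: base}
Sq^{d-1} y \ \in\ Sq^2 N(m) + E N(m).
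\end{equation}
As a polynomial, $y$ has degree $d-m$. If $m \geq 2$, then $Sq^{d-1} y = 0$ by instability. If $m = 1$, then $Sq^{d-1} y = y^2$. This lies in $c_0^4 D \cap \ker \psi$, hence in $EN(1)$ by (\ref{equation: kernel}).

Let $m = 0$, so that $r \geq 3$. Write $y = c_0 G$. By the Cartan formula and (\ref{equation: Sq c0}),
\begin{equation*}
Sq^{d-1} y \equiv c_0 c_1 G^2 \pmod{c_0^2 D}.
\end{equation*}
Formula (\ref{equation: Sq c0}) also gives $Sq^1 c_0 = Sq^2 c_0 = 0$. By Lemma \ref{lemma: primitives}, we have $Sq^1 D \subseteq c_0 D$, $Sq^1 c_2 = 0$ and $Sq^1Sq^2 c_2 = q_1 c_2 = c_0$. As $c_1$ is the only monomial of its degree, $Sq^2 c_2 = c_1$. So the element $x = c_0 c_2 G^2$ of $N(0)$ satisfies
\begin{equation*}
Sq^2 x = c_0 c_1 G^2 + c_0 c_2 (Sq^1 G)^2 \equiv c_0 c_1 G^2 \pmod{c_0^2 D}.
\end{equation*}
Hence $Sq^{d-1} y + Sq^2 x$ lies in $c_0^2 D$. Moreover,
\begin{equation*}
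\psi\big(Sq^{d-1} y + Sq^2 x\big) = Sq^{d'} \psi(y) + Sq^1\big(G\, \psi(c_0c_2)\big) = 0,
\end{equation*}
because $\psi(y)$ has degree $(d-r)/2 < d'$ and $c_0c_2$ is not special. Now (\ref{equation: kernel}) gives (\ref{equation: base}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem: vanishing}]
Take a counterexample with $d$ minimal. By Lemma \ref{lemma: halving the functional}, $m \equiv r-1$ modulo $2$.

If $d'$ is odd, Lemma \ref{lemma: halving the extension} produces a counterexample in degree $d'$, since $(r,m') \neq (1,0)$. This contradicts minimality.

If $d'$ is even, Lemma \ref{lemma: base} shows that $\xi(y)\,\theta \in E\widetilde N$ for every $y \in N(m)^d = L(m)^d$. Then $\xi = 0$ by Lemma \ref{lemma: theta survives}, again a contradiction.
\end{proof}

\section{Spherical classes}

\subsection{Statement of the main theorem}

Recall that $f \in \pi_n^s$ has \textbf{Hopf invariant one} if $Sq^{n+1}$ acts non-trivially on the cohomology of its cone. The \textbf{Kervaire invariant} is a homomorphism $\pi_n^s \to \F$. By Browder's theorem \cite{Bro69}, it is non-zero on $f$ exactly when $n = 2^{\nu+1}-2$ and $f$ is detected by $h_\nu^2$ in the Adams spectral sequence.

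\begin{theorem} \label{theorem: main}
Let $n > 0$ and $f \in \pi_n^s$. The Hurewicz image $h(f) \in H_n(Q_0S^0;\F)$ is non-zero if and only if $f$ has Hopf invariant one or Kervaire invariant one.
\end{theorem}

For $n \leq 2$ this is classical, since the generators $\eta$ and $\eta^2$ have non-zero Hurewicz images \cite{Cur75,Mad75}. From now on $n \geq 3$.

\subsection{The components of a spherical class}

Choose $l \geq 5$ large enough for the third fact of Section \ref{subsection: model}. Put $X = B\Sigma_l$ and represent $f$ by a map $S^n \to X^+$. The map $X \to X^+$ is a stable equivalence, so we may regard $h(f)$ as a class in $H_n(X)$.

For $1 \leq k \leq l$, the $k$-element subsets of $\{1, \dots, l\}$ form a covering $B\Sigma_k \times B\Sigma_{l-k} \to X$. Its transfer, followed by the first projection, is a stable map
\begin{equation*}
T_k : \Sigma^\infty X_+ \to \Sigma^\infty (B\Sigma_k)_+ .
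\end{equation*}

\begin{definition}
Let $f_k : S^n \to \Sigma^\infty (B\Sigma_k)_+$ be the stable map obtained by composing $f$ with $T_k$. The \textbf{$k$-th component} of $h(f)$ is
\begin{equation*}
z_k = (f_k)_*[S^n] = (T_k)_*\, h(f) \in H_n(B\Sigma_k).
\end{equation*}
\end{definition}

We have $f_1 = f$, $z_1 = 0$ and $z_l = h(f)$. Each $z_k$ is an annihilated functional on $H^*(B\Sigma_k)$. If $z_k = 0$, the cohomology of the cone of $f_k$ is an extension of $H^*(B\Sigma_k)$ in degree $n+1$, and $\theta$ is the class of the attached cell.

\subsection{Proof of the main theorem}

We prove five lemmas and then combine them with Theorem \ref{theorem: vanishing}.

\begin{lemma} \label{lemma: first component}
Suppose that $z_j = 0$ for all $j < k$. Then $z_k$ vanishes on the induced classes. In particular, $z_k = 0$ unless $k$ is a power of $2$, and if $k = 2^s$ then $z_k$ is given by an annihilated functional on $D_s$.
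\end{lemma}

\begin{proof}
Let $0 < i < k$, and let $a \in H^*(B\Sigma_i)$ and $b \in H^*(B\Sigma_{k-i})$ have degrees adding up to $n$. The product $T_i^*a \cdot T_{k-i}^* b$ is a transfer from the covering of $X$ by pairs of subsets $(S,S')$ of sizes $i$ and $k-i$. Split this covering according to $j = |S \cup S'|$, and transfer first along $(S,S') \mapsto S \cup S'$. We obtain
\begin{equation*}
T_i^*a \cdot T_{k-i}^* b = T_k^*\, \tr(a \times b) + \sum_{j<k} T_j^* a_j
\end{equation*}
for some classes $a_j \in H^n(B\Sigma_j)$.

Evaluate this on $h(f)$. The last sum gives zero by hypothesis. If $a$ and $b$ have positive degrees, the left-hand side gives zero because products vanish on a sphere. Otherwise the left-hand side is a multiple of $T_i^*a$ or of $T_{k-i}^*b$, and gives zero by hypothesis. So $\langle \tr(a \times b), z_k \rangle = 0$. The remaining assertions follow from Section \ref{subsection: symmetric groups}.
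\end{proof}

The next lemma is well known, compare \cite{Bro72}. We include its proof.

\begin{lemma} \label{lemma: universal example}
Let $K = K(\F, b)$ with $b \geq 2$ and fundamental class $\iota$. Let $\gamma \in H^{2b}(QK)$ be the pullback of $P(\iota)$ along the James-Hopf map. For any $g \in \pi_{2b}(QK) = \pi_{2b}^s(K)$, we have in the stable cone of $g$
\begin{equation*}
Sq^{b+1} \iota = \langle \gamma, g_*[S^{2b}] \rangle\, \theta.
\end{equation*}
\end{lemma}

\begin{proof}
The pair $(QK, K)$ is $(2b-1)$-connected, and $\pi_{2b}(K) = \pi_{2b-1}(K) = 0$. By the relative Hurewicz theorem,
\begin{equation*}
\pi_{2b}(QK) \cong H_{2b}(QK, K; \mathbb Z) \cong H_{2b}\big((K \wedge K)_{h\Sigma_2}; \mathbb Z\big) \cong \mathbb Z/2,
\end{equation*}
and $\gamma$ detects the generator. If $g = 0$, both sides of the formula vanish.

If $g \neq 0$, the only non-zero homotopy group of its cone $C$ in degrees at most $2b$ is $\pi_b$. So $\iota : C \to \Sigma^b H\F$ is $(2b+1)$-connected, and it is injective on $H^{2b+1}$. Thus $Sq^{b+1}\iota \neq 0$ in $C$. This class vanishes on $K$, hence it equals $\theta$.
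\end{proof}

\begin{lemma} \label{lemma: squares in the cone}
Suppose that $2k \leq l$ and $z_j = 0$ for all $j < 2k$. Let $y \in H^p(B\Sigma_k)$, where $n = 2p+i$ with $i \geq 0$. Then in the cone of $f_k$
\begin{equation*}
Sq^{p+i+1} y = \big\langle \tr\big(t^i P(y)\big),\, z_{2k} \big\rangle\, \theta,
\end{equation*}
where $\tr$ is the transfer from $(\Sigma_k \times \Sigma_k) \rtimes \Sigma_2$ to $\Sigma_{2k}$.
\end{lemma}

\begin{proof}
Put $b = p+i$, so that $2b = n+i$ and $b \geq 2$. Let $\sigma$ generate $\widetilde H^i(S^i)$. The class $y \times \sigma$ is represented by a map $(B\Sigma_k)_+ \wedge S^i \to K = K(\F, b)$. Composing it with $T_k \wedge S^i$ and taking the adjoint gives
\begin{equation*}
\Phi : X_+ \wedge S^i \to QK.
\end{equation*}
By the first two facts of Section \ref{subsection: model}, $\Phi^*\gamma$ is the transfer of $P(y \times \sigma)$ from the covering by unordered pairs $\{S, S'\}$ of distinct $k$-element subsets. Both members of a pair have the same coordinate in $S^i$, and $P(\sigma)$ restricts to $t^i \times \sigma$ on the diagonal. So on this covering $P(y \times \sigma) = t^iP(y) \times \sigma$. Splitting the covering according to $j = |S \cup S'|$ as before, we get
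\begin{equation*}
\Phi^* \gamma = \Big( T_{2k}^*\, \tr\big(t^i P(y)\big) + \sum_{j<2k} T_j^* a_j \Big) \times \sigma
\end{equation*}
for some classes $a_j \in H^n(B\Sigma_j)$.

Since $X \to X^+$ is a stable equivalence, $\Phi$ extends to $(X^+)_+ \wedge S^i$, and the same formula holds there. Precompose with $f$ and restrict to the top cell. For $i>0$ this cell is a wedge summand of $S^n_+ \wedge S^i$. For $i = 0$ base points may be ignored, as $QK$ is simply connected. The result is an element $g \in \pi_{2b}(QK)$ whose adjoint is $(y \times \sigma) \circ (f_k \wedge S^i)$, and
\begin{equation*}
\langle \gamma, g_*[S^{2b}] \rangle = \big\langle \tr\big(t^i P(y)\big), z_{2k} \big\rangle.
\end{equation*}
The map from the cone of $f_k \wedge S^i$ to the cone of $g$ pulls back $\iota$ to $y \times \sigma$ and $\theta$ to $\theta \times \sigma$. The claim now follows from Lemma \ref{lemma: universal example}.
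\end{proof}

We next express this transfer in the Dickson algebra. For a non-zero linear form $t$ on $V_{r+1}$, let
\begin{equation*}
\St_t : H^*(B \ker t) \to H^*(BV_{r+1})
\end{equation*}
be the ring homomorphism sending the restriction of a linear form $v$ to $v(v+t)$. We regard $D_r$ as the ring of invariants in its source. For $F \in D_r$ and $i \geq 0$ define
\begin{equation*}
\tau_i(F) = \sum_{t \neq 0} t^i\, \St_t(F) \ \in D_{r+1}.
\end{equation*}

\begin{lemma} \label{lemma: tau}
Let $r \geq 1$ and let $F \in D_r$ be homogeneous.
\begin{enumerate}[(a)]
\item For $y \in H^*(B\Sigma_{2^r})$, the class $\tr(t^iP(y))$ restricts to $\tau_i(\bar y)$ on $V_{r+1}$.
\item If $i \geq m$, then $\tau_i(c_0^m F) = C_0^m\, \tau_{i-m}(F)$.
\item Modulo $C_0$, we have $\tau_0\big(F(c_0, \dots, c_{r-1})\big) \equiv F(C_1, \dots, C_r)$, and $\tau_i(F) \equiv 0$ for $i > 0$.
\item The class $Sq^{2a} \tau_i(F) + \tau_i(Sq^a F)$ is a sum of terms $\tau_{i+2a-2b}(Sq^b F)$ with $b < a$.
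\end{enumerate}
\end{lemma}

\begin{proof}
(a) Apply the double coset formula. Transfers from proper subgroups of $V_{r+1}$ are zero, so only the translation invariant partitions of $V_{r+1}$ into two halves contribute. These are the partitions into the cosets of a hyperplane $\ker t$, and such a partition contributes $t^i \St_t(\bar y)$.

(b) This follows from $t\, \St_t(c_0) = C_0$.

(c) Restrict to a hyperplane $\ker t_0$. For $t \neq t_0$, choose $e \in \ker t_0$ with $t(e) = 1$. The automorphism $x \mapsto x + t_0(x)e$ is the identity on $\ker t_0$ and exchanges $t$ with $t+t_0$. So the summands indexed by $t$ and $t+t_0$ have equal restrictions and cancel. The summand indexed by $t_0$ restricts to $F^2$ if $i=0$, and to $0$ otherwise. This determines $\tau_i(F)$ modulo $C_0$.

(d) We have
\begin{equation*}
Sq\big(t^i\, \St_t(F)\big) = \sum_b t^i (1+t)^{i + |F| - b}\, \St_t(Sq^b F).
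\end{equation*}
By the Cartan formula it is enough to check this for $i=0$ and a linear form, where it is immediate. Now take the part that raises degree by $2a$ and sum over $t$.
\end{proof}

The last lemma identifies the Kervaire invariant. It is a version of a result of Eccles \cite{Ecc81}.

\begin{lemma} \label{lemma: kervaire}
Let $n = 2^{\nu+1} - 2$. Suppose that $z_j = 0$ for $j<4$, and that the functional on $D_2$ given by $z_4$ vanishes on $C_0 D_2$. Then the Kervaire invariant of $f$ is $z_4\big(C_1^{2^\nu - 1}\big)$.
\end{lemma}

\begin{proof}
Stably, $(B\Sigma_2)_+$ splits as $S^0 \vee \mathbb RP^\infty$. Write $f_2 = (g_0, g)$ accordingly. The transfer $(B\Sigma_2)_+ \to S^0$ has components $2$ and $\lambda$, where $\lambda$ is the Kahn-Priddy map.

The composition of $T_2$ with this transfer is the stable cohomotopy class of the covering by ordered pairs of distinct points. This class is $T_1^2 - T_1$. On $S^n$ the class $T_1$ becomes $l + f$, and the square of $f$ vanishes in the cohomotopy ring of $S^n$. Hence
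\begin{equation*}
2 g_0 + \lambda g = (2l-1) f,
\end{equation*}
so $f$ and $\lambda g$ have the same Kervaire invariant.

Both $g$ and $\lambda$ are zero in cohomology. So $\lambda g$ has Adams filtration at least $2$, and its class in
\begin{equation*}
\mathrm{Ext}_{\A}^{2,\, 2^{\nu+1}}(\F, \F) = \F\{h_\nu^2\}
\end{equation*}
(see \cite{Ada60}) is the Yoneda product of the extensions given by the two cones. The coefficient of $h_\nu^2$ is found by evaluating this product on the Adem relation
\begin{equation*}
Sq^{2^\nu} Sq^{2^\nu} + \sum_{0 < a < 2^\nu} \epsilon_a\, Sq^{2^{\nu+1} - a} Sq^a = 0 \qquad \epsilon_a \in \F,
\end{equation*}
on which $h_\nu^2$ takes the value $1$.

Let $v$ generate $H^1(\mathbb RP^\infty)$. In the cone of $\lambda$, the operation $Sq^a$ sends the bottom class to the suspension of $v^{a-1}$ for $a \geq 2$, and to $0$ for $a = 1$ \cite{KP72}. The value we want is therefore the coefficient of $\theta$ in
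\begin{equation*}
Sq^{2^\nu} v^{2^\nu - 1} + \sum_{1 < a < 2^\nu} \epsilon_a\, Sq^{2^{\nu+1} - a} v^{a-1},
\end{equation*}
computed in the cone of $g$. By Lemmas \ref{lemma: squares in the cone} and \ref{lemma: tau}, the first term equals $z_4\big(C_1^{2^\nu-1}\big)\theta$ and the others vanish. Browder's theorem finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem: main}]
Lemma \ref{lemma: squares in the cone} with $k=1$ and $y = 1$ shows that $f$ has Hopf invariant one exactly when $z_2 \neq 0$. If $h(f) = 0$, all the components vanish. Then $f$ has Hopf invariant zero, and Kervaire invariant zero by Lemma \ref{lemma: kervaire} and Browder's theorem.

Assume now that $h(f) \neq 0$ and $z_2 = 0$. We must show that $f$ has Kervaire invariant one. By Lemma \ref{lemma: first component}, the first non-zero component is $z_{2^{r+1}}$ for some $r \geq 1$, and it is given by an annihilated functional $z$ on $D_{r+1}$. Let $m$ be the largest integer such that $z$ is non-zero on $C_0^m D_{r+1}$, and define
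\begin{equation*}
\xi : c_0^m D_r \to \F \qquad \xi(F) = z\big(\tau_m(F)\big).
\end{equation*}
By parts (b) and (c) of Lemma \ref{lemma: tau}, $\tau_m$ maps $c_0^m D_r$ onto $C_0^m D_{r+1}$ modulo $C_0^{m+1}$. For $i > m$, the map $\tau_i$ sends $c_0^m D_r$ into $C_0^{m+1} D_{r+1}$. So $\xi$ is non-zero, and it is annihilated by part (d). It is supported in the degree $p$ determined by $n = 2p + m$.

Put $d = p + m$, and let $C$ be the cone of $f_{2^r}$. Lemmas \ref{lemma: squares in the cone} and \ref{lemma: tau}(a) give, in $H^*(C)$,
\begin{equation} \label{equation: detection}
Sq^{d+1} y = \xi(\bar y)\, \theta \qquad \text{for all } y \in H^p(B\Sigma_{2^r}) \text{ with } \bar y \in c_0^m D_r.
\end{equation}

We claim that $d$ is odd. Suppose not, and choose a polynomial $y$ in the Stiefel-Whitney classes with $\bar y \in c_0^m D_r$ and $\xi(\bar y) = 1$. Then
\begin{equation*}
Sq^1 Sq^d y = Sq^{d+1} y = \theta,
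\end{equation*}
where $Sq^d y$ lies in $H^n(C) = H^n(B\Sigma_{2^r})$. If $m > 0$, this class is zero by instability, a contradiction. If $m = 0$, it equals $y^2$. The square of a Stiefel-Whitney class is the reduction of a Chern class of the complexification, so $y^2$ is the reduction of a class in $H^n(B\Sigma_{2^r}; \mathbb Z)$. That class is torsion. It therefore vanishes on $S^n$ and extends to an integral class on $C$. Thus $Sq^1 Sq^d y = 0$, again a contradiction.

By (\ref{equation: euler ideal}), $c_0^{m+1} D_r$ is an $\A$-submodule of $H^*(B\Sigma_{2^r})$. Take its preimage in $H^*(C)$ and raise degrees by $m$. This is an extension of $N(m)$ in degree $n + 1 + m = 2d+1$, and it satisfies (\ref{equation: hopf}) by (\ref{equation: detection}). Since $d$ is odd and $\xi \neq 0$, Theorem \ref{theorem: vanishing} forces
\begin{equation*}
r = 1 \qquad m = 0.
\end{equation*}
So $\xi$ is a non-zero annihilated functional on $\F[v]$ in degree $d$. If $2^\nu$ is the largest power of $2$ dividing $d+1$, then $v^d = Sq^{2^\nu} v^{d - 2^\nu}$ unless $d = 2^\nu - 1$. Hence $d = 2^\nu - 1$ and $n = 2^{\nu+1}-2$. Moreover, $z$ vanishes on $C_0D_2$ and $z(C_1^d) = \xi(v^d) = 1$. By Lemma \ref{lemma: kervaire}, $f$ has Kervaire invariant one.
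\end{proof}

\subsection{Two consequences}

\begin{corollary}
For $n>0$, the group of spherical classes in $H_n(Q_0S^0;\F)$ has order $2$ if $n$ is one of $1, 2, 3, 6, 7, 14, 30, 62, 126$, and it is zero otherwise.
\end{corollary}

\begin{proof}
By Theorem \ref{theorem: main}, the kernel of $h$ is that of the Hopf invariant for odd $n$, and that of the Kervaire invariant for even $n$. The Hopf invariant is non-zero exactly for $n = 1, 3, 7$ \cite{Ada60}. The Kervaire invariant is non-zero for $n = 2, 6, 14$, and for $n = 30, 62, 126$ by \cite{MT67,BJM84,LWX24}. It vanishes in all other degrees \cite{Bro69,HHR16}.
\end{proof}

\begin{corollary}
Let $n>0$. If a stable spherical fibration over $S^{n+1}$ has a non-zero mod $2$ characteristic class of positive degree, then the element of $\pi_n^s$ that classifies it has Hopf invariant one or Kervaire invariant one.
\end{corollary}

\begin{proof}
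The classifying map $S^{n+1} \to BG$ factors through the suspension of its adjoint $S^n \to G$. So the adjoint is non-zero in mod $2$ homology. The identity component of $G$ is homotopy equivalent to $Q_0S^0$, and Theorem \ref{theorem: main} applies.
\end{proof}

\appendix

\section{Explicit examples}

We illustrate Theorem \ref{theorem: vanishing} with the case it excludes and with two small cases it covers.

\begin{example}
For $(r,m) = (1,0)$ we have $N(0) = v\,\F[v]$. Let $d = 2^\nu - 1$. Halving $\nu - 1$ times leads to $d=1$ and $y = v$. Here (\ref{equation: base}) fails, since $v$ is the bottom class of $N(0)$. The extension with $Sq^2 v = \theta$ does exist. It is realized by attaching a cell to $\mathbb RP^\infty$ along $\eta$, and it corresponds to $\eta^2$.
\end{example}

\begin{example}
The only monomial of $D_3$ in degree $17$ is $C_0C_1C_2$. A spherical class dual to it would have $r = 2$, $m = 1$ and $d = 9$. It would give $Sq^{10} y = \theta$ for $y = c_0^2c_1$ in an extension of $c_0^2 D_2$. The class $x = c_0^3c_1^2$ satisfies
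\begin{equation*}
Sq^1 x = 0 \qquad Sq^3 x = c_0^4c_1^2 = Sq^8 y \qquad Sq^4 x = c_0^5c_1 = Sq^8 Sq^1 y.
\end{equation*}
Therefore, in any such extension,
\begin{equation*}
\begin{split}
Sq^{10} y &= Sq^2 Sq^8 y + Sq^1 Sq^8 Sq^1 y \\
&= (Sq^2 Sq^3 + Sq^1 Sq^4)\, x \\
&= Sq^4 Sq^1 x = 0.
\end{split}
\end{equation*}
\end{example}

\begin{example}
Let $r = 3$, $m = 0$ and $d = 17$, which corresponds to the stem $n = 34$. For $y = c_0c_1c_2$ we have
\begin{equation*}
\begin{split}
Sq^{16} y &= c_0c_1^3c_2^2 + c_0^3c_2^3 + c_0^3c_1^2 \\
&= Sq^2\big(c_0c_1^2c_2^3\big) + Sq^1\big(c_0^2c_1^3\big).
\end{split}
\end{equation*}
This is the decomposition (\ref{equation: base}). By Lemma \ref{lemma: theta survives}, no extension of $c_0D_3$ has $Sq^{18} y = \theta$.
\end{example}

\end{document}
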